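\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dreg}{\delta^{\rm reg}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\dist}{\operatorname{dist}}

\title{A bandwidth theorem for exact decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\dreg_k$ be the degree threshold above which large regular graphs have an approximate $K_k$-decomposition. For $k\ge3$, we prove that every regular $n$-vertex graph $G$ of degree at least $(\dreg_k+o(1))n$ decomposes into any given collection of regular $n$-vertex $k$-chromatic separable graphs of bounded degree, provided only that their degrees add up to that of $G$. For $k=2$ the same holds with $2/3$ in place of $\dreg_k$. These degree conditions are asymptotically best possible. Thus for regular graphs the error term in the bandwidth theorem for approximate decompositions of Condon, Kim, K\"uhn and Osthus can be removed entirely.

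In particular, the threshold for decompositions into $K_k$-factors, which Glock, Joos, Kim, K\"uhn and Osthus asked about, equals $\dreg_k$ for all $k\ge3$. We also obtain decompositions of dense regular graphs into powers of Hamilton cycles, and into $F$-factors for an arbitrary graph $F$.
\end{abstract}

\maketitle

\section{Introduction}

There is by now a general theory of the minimum degree which forces one copy of a sparse spanning graph. Many classical problems of design theory, such as Kirkman's schoolgirl problem and the Oberwolfach problem, ask for much more in a much more special host: they require a partition of all edges of $K_n$ into prescribed spanning graphs.

Condon, Kim, K\"uhn and Osthus~\cite{CKKO} connected these subjects. They gave a degree condition under which almost all edges of a regular graph can be covered by prescribed spanning graphs of small bandwidth. We show that if the prescribed graphs are regular, then every edge can be covered. Outside the bipartite case, where a parity obstruction appears, this needs no increase in the degree.

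\subsection{Previous results: degree conditions for embeddings and decompositions}
An $n$-vertex graph $H$ is \emph{$\eta$-separable} if one can delete at most $\eta n$ vertices so that all remaining components have order at most $\eta n$. For graphs of bounded degree, $o(1)$-separability is equivalent to bandwidth $o(n)$, and it holds in every proper minor-closed class (see~\cite{BPTW}). We call $H$ \emph{$k$-chromatic} if $\chi(H)\le k$. By the bandwidth theorem of B\"ottcher, Schacht and Taraz~\cite{BST}, minimum degree $(1-1/k+o(1))n$ forces every $k$-chromatic $o(1)$-separable spanning graph of bounded degree.

For decompositions into a fixed graph $F$, the results of Barber, K\"uhn, Lo and Osthus~\cite{BKLO} and of Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} show that the threshold is at most the maximum of its fractional version and $1-1/(\chi(F)+1)$. Montgomery~\cite{Mon} bounded the fractional threshold of $K_k$ by $1-1/(100k)$. Recently, Delcourt and Postle~\cite{DP2} proved the conjecture of Nash-Williams that the threshold for triangles is $3/4$. For $k\ge4$ the threshold is unknown, and it is larger than $1-1/(k+1)$ by~\cite{DHLP}.

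\subsection{Previous results: decompositions into spanning graphs}
A collection $\cH$ of graphs \emph{packs} into $G$ if $G$ contains pairwise edge-disjoint copies of its members. Write $e(\cH):=\sum_{H\in\cH}e(H)$. A packing with $e(\cH)=e(G)$ is a \emph{decomposition} of $G$ into $\cH$. An \emph{$F$-factor} is a spanning union of vertex-disjoint copies of $F$.

Ray-Chaudhuri and Wilson~\cite{RW} decomposed large complete graphs into $K_k$-factors under the necessary divisibility conditions, and Dukes and Ling~\cite{DL} did the same for $F$-factors. Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO} solved the Oberwolfach problem for large $n$. More generally, they decomposed $K_n$ into regular separable graphs of bounded degree, assuming that linearly many of these are copies of one $2$-regular graph. For dense quasirandom hosts, Keevash and Staden~\cite{KS} allowed arbitrary $2$-regular graphs. Ehard and Joos~\cite{EJ} allowed regular graphs of bounded degree, linearly many of which have linearly many vertices in components of bounded order. These three proofs rely on Keevash's work on designs~\cite{Kee}.

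Far less is available under a degree condition alone. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} found the exact thresholds for perfect matchings and Hamilton cycles, and Cheng, Glock and Lane~\cite{CGL} recently treated perfect matchings in hypergraphs. The problem of determining the threshold for $K_k$-factors was posed in~\cite{GJKKO}. The theorem of~\cite{CKKO}, which rests on the blow-up lemma for approximate decompositions~\cite{KKOT}, applies to all separable graphs of bounded degree, but leaves $\nu e(G)$ edges uncovered for a fixed $\nu>0$. The first open question in~\cite{CKKO} asks to improve this error term.

\subsection{Main result: decompositions into regular separable graphs}
Our degree condition involves the following parameter from~\cite{CKKO}.

\begin{definition}
For $k\ge2$, let $\dreg_k$ be the infimum of those $\delta\ge0$ for which the following holds for every $\nu>0$ and all sufficiently large $n$: in every regular $n$-vertex graph $G$ of degree at least $\delta n$, some edge-disjoint copies of $K_k$ cover at least $(1-\nu)e(G)$ edges. Let $\hat\delta_k:=\max\{2/3,\dreg_k\}$.
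\end{definition}

We have $\hat\delta_2=2/3$. For $k\ge3$, it is shown in \cite[Section~3.3]{CKKO} (using~\cite{HR,Mon}) that
\begin{equation}\label{eq:bounds}
1-\frac1{k+1}\le\dreg_k=\hat\delta_k\le1-\frac1{100k}.
\end{equation}
Moreover, $\dreg_3=3/4$ by~\cite{DP2}. As in~\cite{CKKO}, an $n$-vertex graph without isolated vertices is \emph{$(k,\eta)$-chromatic} if it has a proper colouring with colours $0,1,\dots,k$ in which at most $\eta n$ vertices have colour $0$.

\begin{theorem}\label{thm:main}
For all integers $\Delta,k\ge2$ and all $\sigma>0$, there exist $\eta>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ be an $n$-vertex graph and let $\cH$ be a collection of $n$-vertex $(k,\eta)$-chromatic $\eta$-separable graphs. Suppose that
\begin{enumerate}[label={\rm(\roman*)}]
\item $G$ is regular of degree at least $(\hat\delta_k+\sigma)n$,
\item each $H\in\cH$ is $r_H$-regular for some $1\le r_H\le\Delta$,
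\item $e(\cH)\le e(G)$.
\end{enumerate}
Then $\cH$ packs into $G$. In particular, if $e(\cH)=e(G)$, then $G$ decomposes into $\cH$.
\end{theorem}

The constant $\hat\delta_k$ cannot be lowered for any $k$. This is shown by $C_4$-factors for $k=2$ and by $K_k$-factors for $k\ge3$ (Proposition~\ref{prop:sharp}). So for $k\ge3$, decomposing a regular graph perfectly into $K_k$-factors has the same threshold as covering almost all of its edges by copies of $K_k$. The case $G=K_n$, $k=\Delta+1$ of Theorem~\ref{thm:main} contains the main result of~\cite{GJKKO}. Here are some further special cases.

\begin{corollary}\label{cor:main}
Let $k\ge3$ and $\sigma>0$, let $n$ be sufficiently large, and let $G$ be a $d$-regular $n$-vertex graph.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $d\ge(\dreg_k+\sigma)n$, $k\mid n$ and $(k-1)\mid d$, then $G$ decomposes into $K_k$-factors.
\item If $d\ge(\dreg_k+\sigma)n$ and $2(k-1)\mid d$, then $G$ decomposes into $(k-1)$th powers of Hamilton cycles.
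\item If $d\ge(3/4+\sigma)n$, then $G$ decomposes into any collection of regular $3$-chromatic planar $n$-vertex graphs whose degrees add up to $d$. If these graphs are bipartite, then $d\ge(2/3+\sigma)n$ suffices.
\end{enumerate}
\end{corollary}

For $2$-regular graphs, the two bounds in (iii) are those proposed in~\cite{GJKKO}. The value $3/4$ uses~\cite{DP2}, but Theorem~\ref{thm:main} itself does not.

Theorem~\ref{thm:main} also applies to irregular graphs which can be combined into regular ones. In this way we extend the theorem of Dukes and Ling to dense regular hosts.

\begin{theorem}\label{thm:factors}
Let $F$ be a $k$-chromatic graph with $f$ vertices and at least one edge, and let $g$ be the greatest common divisor of the differences of its degrees (so $g=0$ if $F$ is regular). Let $\sigma>0$, let $n$ be sufficiently large, and let $G$ be a $d$-regular $n$-vertex graph with $d\ge(\hat\delta_k+\sigma)n$. Then $G$ decomposes into $F$-factors if and only if
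\[
f\mid n,\qquad t:=\frac{df}{2e(F)}\in\Z\qquad\text{and}\qquad d-t\,\delta(F)\in g\Z .
\]
\end{theorem}

Our results leave the following questions open.
\begin{itemize}
\item What is the value of $\dreg_k$ for $k\ge4$?
\item If the graphs in $\cH$ need not be regular, does Theorem~\ref{thm:main} hold with (iii) replaced by $e(\cH)\le e(G)-O(n)$?
\item Can separability be omitted from Theorem~\ref{thm:main} when $k=\Delta+1$?
\end{itemize}

The main new ingredient is an absorbing lemma (Lemma~\ref{lem:absorb}) which needs neither small components nor vertices of low degree. We combine it with the approximate theorem of~\cite{CKKO}. No existence theorem for designs is used.

\section{Outline of the argument}

We reserve a sparse random subgraph $X$ of $G$ and use a few graphs from $\cH$ to build an absorber $A$ for $X$. Most of $\cH$ is then packed into the rest of $G$ by~\cite{CKKO}. A few further graphs cover the leftover edges, taking all their other edges from $X$. Since all graphs involved are regular, the degrees of the unused part $Y$ of $X$ are known in advance. So we need $A\cup Y$ to be decomposable for every $Y\subseteq X$ with these degrees. This overall scheme is well established (see e.g.~\cite{KO,BKLO,GJKKO}). Absorbers for all subgraphs of a reserve, assembled from pieces of bounded size, are the basis of the refined absorption method of Delcourt and Postle~\cite{DP1}.

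Our graphs are spanning, and we know nothing about their local structure. We therefore alter a packing in only one way: within each graph, we permute the images of some vertices which are far apart. If the neighbourhoods of these vertices are placed on the lines of a transversal design, then the resulting changes cancel almost completely. All that happens is that one perfect matching of a small complete bipartite graph is replaced by another.

We must combine such operations so as to reach every $Y$. There is room for only a small multiple of $n^2$ operations, so we cannot provide one for each $4$-cycle of $X$. We proceed in three stages. First, a product of two expanders gives a small family of formal $4$-cycles which generates all degree-preserving changes of $X$ with bounded coefficients (Lemma~\ref{lem:squares}). These cycles need not lie in $G$, and they may overlap heavily. Second, we route their coefficients through further expanders. This turns the global change into changes inside subgraphs of $G$ of bounded order (Lemma~\ref{lem:cells}). Third, we express each of these by exchanges of perfect matchings (Lemma~\ref{lem:cores}). The use of $4$-cycles in the last stage, and the role of the degree $(1-1/(k+1))n$, follow the switchers of~\cite{GKLMO}.

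Section~\ref{sec:prelim} contains the tools and the extremal examples. In Section~\ref{sec:embed} we show how to complete a partial embedding of a single graph. The absorber is built in Section~\ref{sec:absorb}, and Theorems~\ref{thm:main} and~\ref{thm:factors} are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $k,\Delta\ge2$ are integers and $[t]:=\{1,\dots,t\}$. We write $a\ll b$ if $a>0$ is sufficiently small in terms of $b$, and we read hierarchies from right to left. The host graph $G$ has vertex set $V$, where $|V|=n$. Its subgraphs are identified with their edge sets. We call $G$ \emph{$\sigma$-dense} if $\delta(G)\ge(k/(k+1)+\sigma)n$. In this case,
\begin{equation}\label{eq:common}
\text{any set of at most $k+1$ vertices has at least $\sigma n$ common neighbours in $G$.}
\end{equation}

For a vector or matrix $z$, let $\|z\|$ be the largest absolute value of an entry. A \emph{signed graph} on $V$ is an integer combination $z=\sum z(uv)\,uv$ of unordered pairs of vertices, where loops $uu$ are allowed. A graph is regarded as the sum of its edges. Define $\partial z\in\Z^V$ linearly by $\partial(uv):=\mathbf e_u+\mathbf e_v$, so $\partial$ maps a graph to its degree vector. We call $z$ \emph{balanced} if $\partial z=0$. If $z$ is balanced and loopless with $\|z\|\le1$, then its edges can be partitioned into closed trails along which the signs alternate. To see this, pair the positive and negative edges at each vertex.

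An $n$-vertex graph $H$ is \emph{$\eta$-admissible} if it is $\eta$-separable and $(k,\eta)$-chromatic, and $1\le\delta(H)\le\Delta(H)\le\Delta$. We always regard $H$ as equipped with a proper colouring $\col\colon V(H)\to\{0,\dots,k\}$ with $|\col^{-1}(0)|\le\eta n$. Write $N[x]:=N_H(x)\cup\{x\}$ and $D:=6k^2$. A set $I\subseteq V(H)$ is \emph{scattered} if its vertices have distance more than $D$ from each other and from $\col^{-1}(0)$. A ball of radius $D$ has at most $\Delta^{D+1}$ vertices. So if $\eta\ll1/k,1/\Delta$, a greedy choice shows that
\begin{equation}\label{eq:scattered}
\text{every $\eta$-admissible graph has a scattered set of size at least $\Delta^{-D-2}n$.}
\end{equation}

Let $\Gamma$ be a graph on $V$. A tuple $(B_1,\dots,B_k)$ of disjoint, possibly empty, subsets of $V$ is \emph{$c$-extendable in $\Gamma$} if there are at least $cn^k$ tuples $(w_1,\dots,w_k)$ which span a $K_k$ in $\Gamma$ and satisfy $B_j\subseteq N_\Gamma(w_i)$ for all $i\ne j$. This property is preserved when the $B_i$ are replaced by subsets.

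\subsection{Tools involving $\eps$-regularity}
A bipartite graph with classes $A,B$ is \emph{$(\eps,\alpha)^+$-regular} if there is $\alpha'\ge\alpha$ such that the density between $A'$ and $B'$ differs from $\alpha'$ by less than $\eps$ whenever $A'\subseteq A$, $B'\subseteq B$, $|A'|\ge\eps|A|$ and $|B'|\ge\eps|B|$. We call it \emph{$(\eps,\alpha)^+$-super-regular} if, in addition, each vertex is adjacent to at least an $\alpha$-fraction of the other class. We use the degree form of Szemer\'edi's regularity lemma (see e.g.~\cite[Lemma~3.5]{CKKO}).

\begin{lemma}\label{lem:reg}
Suppose $1/n\ll1/M\ll\eps<1$ and $\alpha>0$. For every $n$-vertex graph $G$ there are a partition $V_0,\dots,V_r$ of $V$ and a subgraph $G'\subseteq G$ with the following properties: $1/\eps\le r\le M$; $|V_0|\le\eps n$; $|V_1|=\dots=|V_r|$; $d_{G'}(v)\ge d_G(v)-(\alpha+\eps)n$ for all $v$; the clusters $V_1,\dots,V_r$ are independent in $G'$; and for distinct $i,j\in[r]$ the graph $G'[V_i,V_j]$ is empty or $(\eps,\alpha)^+$-regular.
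\end{lemma}

The next lemma is \cite[Lemma~3.6]{CKKO}, applied to $H[Y]$ and the sets $N_H(x)\cap Y$ with $x\notin Y$.

\begin{lemma}\label{lem:partial}
Suppose $1/m\ll\eps\ll c,\alpha,1/\Delta$. Let $R$ be a graph on $[r]$. Let $U_1,\dots,U_r$ be disjoint vertex sets in a graph $\Gamma$, with $m\le|U_i|\le2m$, such that $\Gamma[U_i,U_j]$ is $(\eps,\alpha)^+$-regular for all $ij\in R$. Let $h\colon H\to R$ be a homomorphism, where $\Delta(H)\le\Delta$. Let $Y\subseteq V(H)$ with $|Y|\le\eps m$, and for $y\in Y$ let $A_y\subseteq U_{h(y)}$ with $|A_y|\ge c|U_{h(y)}|$. Then there is an embedding $\phi$ of $H[Y]$ into $\Gamma$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\phi(y)\in A_y$ for all $y\in Y$,
\item for all $x\in V(H)\setminus Y$, the set $\phi(N_H(x)\cap Y)$ has at least $(\alpha/2)^\Delta|U_{h(x)}|$ common neighbours in $U_{h(x)}$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Blow-up lemma~\cite{KSS}, see also~\cite{BST}]\label{thm:blowup}
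Suppose $1/m\ll\eps\ll c,\alpha,1/\Delta,1/q$. Let $U_1,\dots,U_q$ be disjoint vertex sets in a graph $\Gamma$, with $m\le|U_i|\le2m$, such that all $\Gamma[U_i,U_j]$ with $i\neq j$ are $(\eps,\alpha)^+$-super-regular. Let $H$ have maximum degree at most $\Delta$ and a partition into independent sets $X_1,\dots,X_q$ with $|X_i|=|U_i|$. Suppose that for each $i$, at most $\eps m$ vertices $x\in X_i$ are given a set $A_x\subseteq U_i$ with $|A_x|\ge c|U_i|$. Then $H$ has an embedding into $\Gamma$ which maps each $X_i$ onto $U_i$ and each of these vertices $x$ into $A_x$.
\end{theorem}

\subsection{Decomposition tools}
The following is the main result of~\cite{CKKO}, restricted to regular hosts.

\begin{theorem}[{\cite[Theorem~1.2]{CKKO}}]\label{thm:approx}
Suppose $1/n\ll\eta\ll\nu,\sigma,1/k,1/\Delta$. Let $G$ be a regular $n$-vertex graph of degree at least $(\max\{1/2,\dreg_k\}+\sigma)n$. Then every collection $\cH$ of $\eta$-admissible graphs with $e(\cH)\le(1-\nu)e(G)$ packs into $G$.
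\end{theorem}

In~\cite{CKKO} the constants depend on a number $\delta$, and all degrees $(\delta\pm\xi)n$ are allowed for some $\xi>0$. Finitely many of the intervals $(\delta-\xi,\delta+\xi)$ cover the above range, which gives the form stated here.

We now show that the degree condition in Theorem~\ref{thm:main} is optimal. Part (ii) is a regular variant of an example of Taylor (see~\cite{BKLO}).

\begin{proposition}\label{prop:sharp}
For each of the following, there are $d$-regular $n$-vertex graphs with $n$ arbitrarily large which satisfy it.
\begin{enumerate}[label={\rm(\roman*)}]
\item Given $k\ge3$ and $0<\delta<\dreg_k$: $d\ge\delta n$, $k\mid n$, $(k-1)\mid d$, and there is no $K_k$-decomposition.
\item $d=2n/3-4$, $4\mid n$, $2\mid d$, and there is no $C_4$-decomposition.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For some $\nu>0$ there are arbitrarily large regular graphs $G_0$ of degree at least $\delta|V(G_0)|$ in which every $K_k$-packing misses at least $\nu e(G_0)$ edges. Haxell and R\"odl~\cite{HR} proved that a fractional $K_k$-decomposition yields a $K_k$-packing missing $o(|V(G_0)|^2)$ edges. So $G_0$ has no fractional $K_k$-decomposition. Replace each vertex by $k(k-1)$ independent copies. The resulting graph is as required, since a $K_k$-decomposition of it would project to a fractional one of $G_0$.

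(ii) Take disjoint sets $A,B,C$ of size $m$, where $m$ is a large multiple of $4$. Place complete graphs on $A$ and $C$, and complete bipartite graphs on $(A,B)$ and $(B,C)$. Delete a perfect matching from each of these four graphs. Choose distinct vertices $a,a'\in A$, $b,b'\in B$, $c,c'\in C$ such that $aa',bc,b'c'$ are edges and $ab,a'b',cc'$ are not, and replace the former three pairs by the latter. The result is $(2m-4)$-regular and has an odd number of edges inside $A$. A $4$-cycle with an edge inside $A$ avoids $C$. As $B$ is independent, it has two or four edges inside $A$.
\end{proof}

\subsection{Miscellaneous}
The next lemma places many small rooted structures edge-disjointly.

\begin{lemma}\label{lem:greedy}
Suppose $1/n\ll\mu\ll c,1/C$. Let $Z$ be a graph on an $n$-set $V$ with $\Delta(Z)\le\mu n$. Let $R_1,\dots,R_N\subseteq V$ be non-empty sets of size at most $C$, with each vertex in at most $\mu n$ of them. For each $t\in[N]$ let $\mathcal T_t\subseteq V^{f_t}$, where $f_t\le C$ and $|\mathcal T_t|\ge cn^{f_t}$. Then we can choose a tuple from each $\mathcal T_t$, with set of entries $S_t$, such that
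\begin{enumerate}[label={\rm(\roman*)}]
\item $|S_t|=f_t$ and $S_t\cap R_t=\emptyset$, and each vertex lies in at most $\sqrt\mu\,n$ of the sets $S_t$,
\item the graphs $E_t:=\binom{R_t\cup S_t}2\setminus\binom{R_t}2$ are edge-disjoint from each other and from $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $N\le\mu n^2$. Choose the tuples in turn, and call a vertex full once it lies in $\lfloor\sqrt\mu\,n\rfloor$ of them. At every step at most $2C\sqrt\mu\,n$ vertices are full, and the union $Z'$ of $Z$ and the earlier graphs $E_{t'}$ has maximum degree at most $5C\sqrt\mu\,n$. So at most $20C^3\sqrt\mu\,n^{f_t}<cn^{f_t}$ tuples contain a full vertex, a repeated vertex or a vertex of $R_t$, or would put an edge of $Z'$ into $E_t$. Choose any other tuple in $\mathcal T_t$.
\end{proof}

The \emph{incidence matrix} of an oriented graph has the column $\mathbf e_u-\mathbf e_v$ for each edge from $u$ to $v$.

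\begin{lemma}\label{lem:flow}
There is an absolute constant $D_0$ such that every finite set $U$ carries an oriented graph of maximum degree at most $D_0$ whose incidence matrix $N$ has the following property. If $b\in\Z^U$ has sum zero, then $b=Ng$ for an integer vector $g$ with $\|g\|\le\|b\|$.
\end{lemma}

\begin{proof}
Take a graph in which at least $\min\{|S|,|U\setminus S|\}$ edges leave each $S\subseteq U$, and orient it arbitrarily. For large $|U|$ almost every $10$-regular graph will do~\cite{Bol}, and for bounded $|U|$ we use the complete graph. Since $|\sum_{u\in S}b(u)|\le\|b\|\min\{|S|,|U\setminus S|\}$, the integral max-flow min-cut theorem gives $g$.
\end{proof}

A \emph{box} in $G$ is a complete $k$-partite subgraph with ordered classes $(B_1,\dots,B_k)$.

\begin{lemma}\label{lem:box}
Suppose $1/n\ll c\ll\sigma,1/k,1/C$, and let $G$ be $\sigma$-dense. Let $J_1,J_2$ be the two vertex classes of an edge or a $4$-cycle of $G$, and put $J_i:=\emptyset$ for $3\le i\le k$. Let $f_1,\dots,f_k\in[C]$. Then there are at least $cn^{f_1+\dots+f_k}$ ways of adding a sequence of $f_i$ new vertices to each $J_i$ so as to obtain a box which is $c$-extendable in $G$.
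\end{lemma}

\begin{proof}
Call $(w_1,\dots,w_k)$ good if it spans a $K_k$ and $J_j\subseteq N_G(w_i)$ for all $i\ne j$. If we choose $w_k,w_{k-1},\dots,w_1$ in this order, then each must be adjacent to at most $k+1$ given vertices. So by~\eqref{eq:common} there are at least $\sigma^kn^k$ good tuples.

For each $i$ pick a sequence of $f_i+1$ independent uniformly random vertices. By $k$ applications of Jensen's inequality, all transversals of these sequences are good with probability at least $\sigma^{k\prod_i(f_i+1)}\ge3c$. Hence at least a $2c$-fraction of the choices for the first $f_i$ entries of all sequences have at least $cn^k$ such completions. Discard the choices which repeat a vertex or meet $J_1\cup J_2$. These form an $O(1/n)$-fraction, and the others give $c$-extendable boxes.
\end{proof}

\section{Extending partial embeddings of a separable graph}\label{sec:embed}

We need a version of the bandwidth theorem in which the images of linearly many small pieces are prescribed. We will apply it both in $G$ itself and in the sparse reserve. The proof follows the usual strategy of joining cliques of the reduced graph by clique walks, as in~\cite{BST,CKKO}. Let $G_p$ be the random subgraph of $G$ which contains each edge independently with probability $p$.

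\begin{lemma}\label{lem:embed}
Suppose $1/n\ll\eta,\rho\ll c,p,\sigma,1/k,1/\Delta$, where $p\le1$, and let $G$ be $\sigma$-dense. With probability at least $9/10$, the graph $\Gamma:=G_p$ has the following property. Whenever
\begin{enumerate}[label={\rm(A\arabic*)}]
\item $Z$ is a graph on $V$ with $\Delta(Z)\le\rho n$,
\item $H$ is $\eta$-admissible, $I\subseteq V(H)$ is scattered, $|I|\le\rho n$, and $P=\bigcup_{x\in I}P_x$ with $P_x\subseteq N[x]$,
\item $\phi_0\colon P\to V$ is injective, and $\big(\phi_0(P_x\cap\col^{-1}(i))\big)_{i\in[k]}$ is $c$-extendable in $\Gamma$ for all $x\in I$,
\end{enumerate}
the map $\phi_0$ extends to a bijection $V(H)\to V$ which maps every edge of $H$ not contained in $P$ to an edge of $\Gamma\setminus Z$.
\end{lemma}

In particular, $G=G_1$ has this property.

\begin{proof}
Choose constants with $\eta,\rho\ll\theta\ll1/M\ll\eps\ll\alpha\ll c,p,\sigma,1/k,1/\Delta$.

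\medskip\noindent{\bf Step 1. Partitioning $G$.}
Apply Lemma~\ref{lem:reg}, and move at most $k$ clusters into $V_0$ so that $k+1$ divides the number $r$ of remaining clusters. Let $R$ be the graph on $[r]$ formed by the pairs $ij$ with $G'[V_i,V_j]$ non-empty. Then $\delta(R)\ge(k/(k+1)+\sigma/2)r$. So each vertex of $R$ has fewer than $r/(k+1)$ non-neighbours, counting itself, and any $k+1$ vertices have a common neighbour. By the Hajnal--Szemer\'edi theorem~\cite{HS}, $R$ contains a $K_{k+1}$-factor $Q$. Let $Q(i)$ be the set of the $k$ neighbours of $i$ in $Q$.

From each $V_i$, move into $V_0$ the at most $k\eps|V_i|$ vertices which have fewer than $(\alpha-\eps)|V_j|$ $G'$-neighbours in $V_j$ for some $j\in Q(i)$. Now $|V_0|\le3k\eps n$. Let $G''$ consist of $G'$ and all edges of $G$ which meet $V_0$. Each $v\in V_0$ has at least $\alpha|V_j|$ neighbours in $V_j$ for at least $(k/(k+1)+\sigma/2)r$ indices $j$. These indices include all vertices of at least $\sigma r/2$ cliques of $Q$. Add $v$ to a cluster of such a clique, choosing one which has so far received the fewest vertices. Each cluster receives at most $7k\eps n/(\sigma r)$ vertices. We obtain a partition $V_1,\dots,V_r$ of $V$ with the following properties.
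\begin{enumerate}[label={\rm(R\arabic*)}]
\item $|V_i|=(1\pm\eps^{1/2})n/r$ for all $i$.
\item $G''[V_i,V_j]$ is $(\eps^{1/5},\alpha/2)^+$-regular for $ij\in R$, and $(\eps^{1/5},\alpha/2)^+$-super-regular for $ij\in Q$.
\item All but at most $\alpha n^2$ edges of $G$ join two clusters which are adjacent in $R$.
\end{enumerate}

By Chernoff's bound, the following hold with probability at least $9/10$. We have $e_{\Gamma\cap G''}(S,T)=p\,e_{G''}(S,T)\pm n^{7/4}$ for all disjoint $S,T\subseteq V$, and $|N_{\Gamma\cap G''}(v)\cap V_j|=p|N_{G''}(v)\cap V_j|\pm n^{3/4}$ for all $v$ and $j$. Assume this from now on, and let $Z,H,I,\phi_0$ be given. Put $\Gamma^*:=(\Gamma\cap G'')\setminus Z$ and $U_i:=V_i\setminus\phi_0(P)$. Since $\rho\ll1/M$, we have the following.
\begin{enumerate}[label={\rm(R\arabic*)},start=4]
\item After any deletion of at most $\eps n/r$ vertices from each cluster, $\Gamma^*$ is $(\eps^{1/6},p\alpha/3)^+$-regular on the pairs of $R$ and $(\eps^{1/6},p\alpha/3)^+$-super-regular on the pairs of $Q$.
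\end{enumerate}

\medskip\noindent{\bf Step 2. Cliques for the prescribed pieces.}
An \emph{ordered clique} is a map $K\colon[k]\to[r]$ with $K(i)K(j)\in R$ for all $i\ne j$. For $x\in I$ and $i\in[k]$, let $N_{x,i}$ be the common $\Gamma$-neighbourhood of $\phi_0(P_x\setminus\col^{-1}(i))$. Consider the at least $cn^k$ tuples $(w_1,\dots,w_k)$ given by (A3). By (R3), for all but $k^2\alpha n^k$ of them the clusters of $w_1,\dots,w_k$ form an ordered clique. At most $cn^k/2$ of them have some $w_i$ in a cluster $V_j$ with $|N_{x,i}\cap V_j|<c|V_j|/(2k)$. So there is an ordered clique $K^x$ with $|N_{x,i}\cap V_{K^x(i)}|\ge c|V_{K^x(i)}|/(2k)$ for all $i$.

Let $A_{x,i}$ consist of those vertices of $N_{x,i}\cap U_{K^x(i)}$ which have no $Z$-neighbour in $\phi_0(P_x)$. Then
\begin{equation}\label{eq:targets}
|A_{x,i}|\ge c|U_{K^x(i)}|/(3k).
\end{equation}

\medskip\noindent{\bf Step 3. Clique walks and a homomorphism.}
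Call two ordered cliques $K,K'$ \emph{close} if they differ in at most one coordinate. In this case $K(i)K'(j)\in R$ for all $i\ne j$. Put $L:=k^2$. Any two ordered cliques $K,K'$ are joined by a sequence $K=K_0,\dots,K_L=K'$ in which consecutive terms are close. Indeed, suppose the current clique agrees with $K'$ in the first $j-1$ coordinates. For $i=j+1,\dots,k$ in turn, replace its $i$th entry by a common neighbour of $K'(j)$ and the other $k-1$ entries. Then the $j$th entry can be replaced by $K'(j)$.

Fix such a sequence for each pair $K,K'$. Define $W_{K,K'}(t)$ to be $K$ for $t\le0$, to be $K_{\lfloor t/2\rfloor}$ for $0\le t\le2L$, and to be $K'$ for $2L\le t\le\infty$. On three consecutive integers this function takes at most two values, and these are close.

Let $S$ be a set of at most $\eta n$ vertices such that the components of $H-S$ have order at most $\eta n$. For $i\in[r]$ let
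\[
\lambda_i:=\frac1n\Big(\sum_{j\in Q(i)\cup\{i\}}|V_j|-k|V_i|\Big).
\]
Then $\sum_i\lambda_i=1$ and $\sum_{i\in Q(j)}\lambda_i=k|V_j|/n$ for all $j$. By (R1), $\lambda_i\ge1/(2r)$. Independently for each component $C$ of $H-S$, pick $i$ with probability $\lambda_i$, and let $K^C$ be a uniformly random ordering of $Q(i)$. Thus each entry of $K^C$ equals $j$ with probability $|V_j|/n$.

Fix an ordered clique $K^*$. For $y\in V(H)$ define $K_y$ by the first applicable line of
\[
K_y:=\begin{cases}
W_{K^x,K^*}(\dist(y,x)-2)&\text{if }\dist(y,x)\le2L+4\text{ for some }x\in I,\\
K^*&\text{if }\dist(y,S\cup I)\le2L+4,\\
W_{K^*,K^C}(\dist(y,S\cup I)-2L-6)&\text{if $y$ lies in the component $C$ of $H-S$.}
\end{cases}
\]
The vertex $x$ in the first line is unique, as $D\ge4L+8$. We claim that the vertices of any set $N[y]$ receive at most two cliques, and that these are close. If $N[y]$ has a vertex at distance less than $2L+2$ from $I$, then the first line applies to all of $N[y]$, with the same $x$. If it has a vertex at distance more than $2L+6$ from $S\cup I$, then the third line applies to all of $N[y]$, with the same $C$. Otherwise all its vertices receive $K^*$. In each case the claim follows.

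Put $h(y):=K_y(\col(y))$ if $\col(y)\ne0$. If $\col(y)=0$, then $|h(N_H(y))|\le k+1$ by the claim, and we let $h(y)$ be a common neighbour of this set in $R$. By the claim, $h$ is a homomorphism from $H$ to $R$.

Call $y$ \emph{deep} if its distance from $S\cup I\cup\col^{-1}(0)$ is more than $D$. At most $\theta n$ vertices are not deep. If $y$ is deep and lies in the component $C$, then $h(y')=K^C(\col(y'))$ for all $y'\in N[y]$. We may fix the cliques $K^C$ so that the following hold for all $j\in[r]$.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item The number of deep $y$ with $h(y)=j$ is $|V_j|\pm2\theta n$.
\item For each $T\subseteq Q(j)$ of size $k-1$, at least $n/(4kr)$ deep vertices $y$ satisfy $h(y)=j$ and $h(N_H(y))\subseteq T$.
\end{enumerate}
Indeed, a deep vertex is counted in (H1) with probability $|V_j|/n$, and in (H2) with probability at least $1/(2kr)$. Each of these $(k+1)r$ counts has variance at most $\sum_C|C|^2\le\eta n^2$, so Chebyshev's inequality applies.

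\medskip\noindent{\bf Step 4. Balancing the class sizes.}
By (H1), we have $|h^{-1}(j)\setminus P|=|U_j|\pm4\theta n$ for all $j$. The sums of $|h^{-1}(j)\setminus P|$ and of $|U_j|$ over all $j$ are equal. Write $i\to j$ if $j$ is adjacent in $R$ to at least $k-1$ vertices of $Q(i)$. In this case (H2) gives at least $n/(4kr)$ deep vertices at which the value of $h$ can be changed from $i$ to $j$.

For all $i,j\in[r]$ there is $\ell$ with $i\to\ell\to j$. To see this, note that there are fewer than $kr/(k+1)$ pairs $(\ell,q)$ with $q\in Q(i)$ and $q\ell\notin R$. So fewer than $r/2$ indices $\ell$ fail $i\to\ell$. Similarly, there are fewer than $kr/(k+1)$ pairs $(\ell,q)$ with $q\in Q(\ell)$ and $qj\notin R$. So fewer than $r/2$ indices fail $\ell\to j$.

Thus two changes transfer one unit from any class to any other, and at most $8\theta rn$ changes achieve $|h^{-1}(j)\setminus P|=|U_j|$ for all $j$. Since $\theta\ll1/M$, the changed vertices can be chosen distinct and pairwise non-adjacent. Then $h$ remains a homomorphism.

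\medskip\noindent{\bf Step 5. Embedding $H$.}
Let $Y$ consist of the vertices outside $P$ which are not deep or were changed. Then $|Y|\le9\theta rn$, and $h$ maps $H-(P\cup Y)$ into $Q$. If $y\notin P$ has a neighbour in $P_x$, then $x$ is unique, $y\in Y$ and $h(y)=K^x(\col(y))$. In this case put $A_y:=A_{x,\col(y)}$. For all other $y\in Y$ put $A_y:=U_{h(y)}$.

By (R4) and~\eqref{eq:targets}, we can apply Lemma~\ref{lem:partial} to $H-P$ and $\Gamma^*$ to obtain an embedding $\phi$ of $H[Y]$. The choice of the sets $A_y$ ensures that all edges between $P$ and $Y$ are mapped into $\Gamma\setminus Z$. At most $\Delta|Y|$ of the remaining vertices $x$ have a neighbour in $Y$. For each of them, $\phi(N_H(x)\cap Y)$ has at least $\frac12(p\alpha/6)^\Delta|U_{h(x)}|$ common $\Gamma^*$-neighbours in $U_{h(x)}\setminus\phi(Y)$. Let $A_x$ be the set of these. By (R4), Theorem~\ref{thm:blowup} applies to the sets $U_i\setminus\phi(Y)$ in each clique of $Q$, and it completes the embedding.
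\end{proof}

\section{Constructing the absorber}\label{sec:absorb}

This section proves our main lemma. It does not require $G$ or the graphs in $\cH$ to be regular.

\begin{lemma}\label{lem:absorb}
Suppose $1/n\ll\eta,\xi\ll\gamma\ll\sigma,1/k,1/\Delta$. Let $G$ be $\sigma$-dense, and let $\cH$ be a collection of $\lceil\gamma n\rceil$ $\eta$-admissible graphs. Let $Y_0\subseteq X\subseteq G$ with $\Delta(X)\le\xi n$. Then there is $A\subseteq G\setminus X$ such that $A\cup Y$ decomposes into $\cH$ for every $Y\subseteq X$ with $\partial Y=\partial Y_0$.
\end{lemma}

\subsection{A small generating family}
A \emph{square} is a signed graph
\[
[u,v,w,x]:=uv-vw+wx-xu,
\]
where the vertices $u,v,w,x$ need not be distinct. Every square is balanced. It is essential that the coefficients in the next lemma are bounded independently of $\xi$.

\begin{lemma}\label{lem:squares}
Suppose $1/n\ll\xi\ll1$, and let $X$ be a graph on $V$ with $\Delta(X)\le\xi n$. Then there is a family $\mathcal Q$ of squares such that
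\begin{enumerate}[label={\rm(\roman*)}]
\item each vertex occurs in at most $\xi^{1/4}n$ members of $\mathcal Q$,
\item every balanced $z$ supported on $X$ with $\|z\|\le1$ equals $\sum_{Q\in\mathcal Q}\lambda_QQ$ for some integers $\lambda_Q$ with $|\lambda_Q|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $W\subseteq V$ of size $\lceil\xi^{1/3}n\rceil$ and a map $f\colon V\to W$ whose fibres have size at most $2\xi^{-1/3}$. Each $w\in W$ lies in $\{f(u),f(v)\}$ for at most $2\xi^{1/3}|W|$ edges $uv\in X$. Apply Lemma~\ref{lem:greedy} on the set $W$, with these root sets and with all pairs allowed as tuples. For each $e=uv\in X$ we obtain $a_e,b_e\in W$ such that the $3e(X)$ pairs $f(u)a_e$, $a_eb_e$, $b_ef(v)$ are distinct and are not loops. Each vertex is chosen at most $|W|$ times.

Let $E$ be the edge set of the oriented graph on $W$ given by Lemma~\ref{lem:flow}, and let $N$ be its incidence matrix. Let $\mathcal Q$ consist of the squares
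\[
Q_e:=[u,v,f(v),f(u)]\quad\text{and}\quad Q'_e:=[f(u),a_e,b_e,f(v)]\qquad\text{for }e=uv\in X,
\]
and the squares $[x,y,x',y']$ for all $(\overrightarrow{xx'},\overrightarrow{yy'})\in E\times E$. A vertex occurs in at most $\xi n+4\xi^{1/3}|W|+|W|+D_0^2|W|$ of these, which gives (i).

Let $z$ be as in (ii), and put $z':=z-\sum_{e\in X}z(e)(Q_e+Q'_e)$. The terms $uf(u)$ cancel because $\partial z=0$, so
\[
z'=-\sum_{e=uv\in X}z(e)\big(f(u)a_e-a_eb_e+b_ef(v)\big).
\]
Thus $z'$ is a balanced loopless signed graph on $W$ with $\|z'\|\le1$. Partition it into alternating closed trails. For each edge $xy$ of a trail, with $x$ in an odd and $y$ in an even position, put $M_{xy}:=z'(xy)$. Let all other entries of $M\in\Z^{W\times W}$ be zero. Then $z'=\sum_{x,y}M_{xy}\,xy$ and $\|M\|\le1$. All row and column sums of $M$ vanish, since each visit of a trail to a vertex contributes $+1$ and $-1$ to the same row or to the same column.

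It now suffices to write $M=N\Lambda N^T$ with $\Lambda\in\Z^{E\times E}$ and $\|\Lambda\|\le2$, since the entries of $\Lambda$ then express $z'$ in terms of the squares $[x,y,x',y']$. By Lemma~\ref{lem:flow}, the column of $M$ indexed by $w$ equals $Ng_w$ for some $g_w\in\Z^E$ with $\|g_w\|\le1$. The vector $g:=\sum_wg_w$ satisfies $Ng=0$ and $\|g\|\le|W|$.

Any integer vector $g'\in\ker N$ with $\|g'\|\le t$ is a sum of $t$ integer vectors in $\ker N$ of norm at most $1$. Indeed, $N$ is totally unimodular, so the non-integer entries of $g'/t$ can be rounded up or down to give an integer vector $g''\in\ker N$. Then $\|g'-g''\|\le t-1$, and we use induction.

So we can write $g=\sum_{w\in W}c_w$ with integer vectors $c_w\in\ker N$ and $\|c_w\|\le1$. Let $\Psi$ be the matrix with columns $g_w-c_w$. Then $N\Psi=M$, $\|\Psi\|\le2$, and every row of $\Psi$ has sum zero. Applying Lemma~\ref{lem:flow} to each row gives $\Psi=\Lambda N^T$ with $\|\Lambda\|\le2$, as required.
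\end{proof}

\subsection{Reduction to subgraphs of bounded order}
A \emph{cell} is a non-empty graph $F\subseteq G$ together with a subgraph $F^0\subseteq F$, its \emph{initial state}. The vertices of the cell are the endpoints of its edges. A \emph{state} of the cell is any $F'\subseteq F$ with $\partial F'=\partial F^0$. Given $Y_0\subseteq X\subseteq G$, an \emph{$(X,Y_0)$-system} is a family $\cS$ of cells with the following properties.
\begin{enumerate}[label={\rm(S\arabic*)}]
\item The initial states are pairwise edge-disjoint, and their union meets $X$ exactly in $Y_0$.
\item For every $Y\subseteq X$ with $\partial Y=\partial Y_0$, one can choose a state $F'$ of each cell $F$ so that $\sum_{F\in\cS}(F'-F^0)=Y-Y_0$.
\end{enumerate}
Different cells may share edges. Let $C_0:=64D_0+4$.

\begin{lemma}\label{lem:cells}
Suppose $1/n\ll\xi\ll\sigma$. Let $G$ be $\sigma$-dense, and let $Y_0\subseteq X\subseteq G$ with $\Delta(X)\le\xi n$. Then there is an $(X,Y_0)$-system in which each cell has at most $C_0$ vertices and each vertex lies in at most $\xi^{1/9}n$ cells.
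\end{lemma}

\begin{proof}
Let $\mathcal Q$ be given by Lemma~\ref{lem:squares}. We call the edges of $X$ and the members of $\mathcal Q$ \emph{nodes}. A node $e\in X$ \emph{lists} the pair $e$, and a node $[u,v,w,x]$ lists the pairs $uv,vw,wx,xu$. For each pair $\pi$ (possibly a loop), place the oriented graph from Lemma~\ref{lem:flow} on the set of nodes which list $\pi$. Call its edges \emph{wires with label $\pi$}. Each node is incident to at most $4D_0$ wires.

For each wire, with label $uv$ say, choose eight paths $uabv$ in $G$ (these are triangles if $u=v$). By~\eqref{eq:common}, each path can be chosen in at least $\sigma^2n^2$ ways. Each vertex is a prescribed end of at most $64D_0\xi^{1/4}n$ paths. So by Lemma~\ref{lem:greedy} we can make all paths edge-disjoint from each other and from $X$, with each vertex on at most $16D_0\xi^{1/8}n$ of them. The \emph{outer part} of $uabv$ is $\{ua,bv\}$ and its \emph{inner part} is $\{ab\}$. Replacing the inner part by the outer part increases the degree vector by $\partial(uv)$.

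For a node $t$, let $F_t$ consist of the paths of all wires incident to $t$, together with the edge $t$ if $t\in X$. We ignore those $F_t$ which are empty. The bounds in the lemma clearly hold. We define the initial states as follows. For each wire, its tail receives the outer parts of four of its paths and the inner parts of the other four, and its head receives the remaining parts. A node $e\in X$ also receives the edge $e$ if $e\in Y_0$. Then (S1) holds.

To verify (S2), let $z:=Y-Y_0=\sum\lambda_QQ$ with $|\lambda_Q|\le2$. Put $z_e:=z(e)e$ for $e\in X$, and $z_Q:=-\lambda_QQ$ for $Q\in\mathcal Q$. Then $\sum_tz_t=0$, and $\|z_t\|\le4$ for all nodes $t$. Apply Lemma~\ref{lem:flow} for each label $\pi$. We obtain integers $g(\omega)\in[-4,4]$ on the wires $\omega$ such that the net outflow from each node $t$ along wires with label $\pi$ is $z_t(\pi)$.

Now give the tail of $\omega$ the outer parts of $4-g(\omega)$ of its paths and the inner parts of the others, and give the head the remaining parts. A node $e\in X$ also receives $e$ if $e\in Y$. Let $F'_t$ be the graph received by $t$. The wires change the degree vector of the graph at $t$ by $-\sum_\pi z_t(\pi)\partial\pi=-\partial z_t$. For $t\in\mathcal Q$ this is zero. For $t=e\in X$ it cancels the change $z(e)\partial e$ caused by $e$ itself. So each $F'_t$ is a state. Every edge of every path is received by exactly one node, both before and after the change. Hence $\sum_t(F'_t-F^0_t)=Y-Y_0$.
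\end{proof}

\subsection{Reduction to perfect matchings}
Let $m_0:=2^{C_0^2}$. A \emph{core} is a cell which is a copy of $K_{m,m}$ for some $m\le m_0$ and whose initial state is a perfect matching. Its states are thus all its perfect matchings. A \emph{$b$-box around} a core is a box $(B_1,\dots,B_k)$ such that the two classes of the core lie in $B_1$ and $B_2$ respectively, and each $B_i$ has exactly $b$ further vertices. The \emph{shell} of the box is the set of its edges outside the core. Each edge of the shell contains one of the further vertices.

\begin{lemma}\label{lem:cores}
Suppose $1/n\ll\xi\ll c\ll\sigma,1/k,1/b$. Let $G$ be $\sigma$-dense, and let $Y_0\subseteq X\subseteq G$ with $\Delta(X)\le\xi n$. Then there are an $(X,Y_0)$-system consisting of cores, and a $b$-box around each core, such that
\begin{enumerate}[label={\rm(B\arabic*)}]
\item every box is $c$-extendable in $G$,
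\item the shells are edge-disjoint from each other, from $X$ and from all cores,
\item each vertex lies in at most $\xi^{1/20}n$ boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS$ be given by Lemma~\ref{lem:cells}. In Steps 1 and 2 we describe how to replace one cell $F\in\cS$, whose states are $F^0,F^1,\dots,F^q$. Note that $q+1\le m_0$. A \emph{new} vertex is one which differs from the vertices of $F$ and from all vertices chosen earlier for $F$.

\medskip\noindent{\bf Step 1. A core for each initial edge.}
For each $e=v_0a_0\in F^0$, use Lemma~\ref{lem:box} to find a core $J_e$ with classes $\{v_0,\dots,v_q\}$ and $\{a_0,\dots,a_q\}$, together with a $c$-extendable $b$-box around it. All vertices except $v_0$ and $a_0$ are new. The initial state of $J_e$ is $\{v_0a_0,\dots,v_qa_q\}$. For each $j\in[q]$, some state of $J_e$ differs from the initial one by
\[
z_{e,j}:=v_0a_j+v_ja_0-v_ja_j-e.
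\]
Let
\begin{equation}\label{eq:zj}
z_j:=F^j-F^0-\sum_{e\in F^0\setminus F^j}z_{e,j}.
\end{equation}
Then $z_j$ is balanced and supported on $G$, and $\|z_j\|\le1$. Its negative edges are the edges $v_0a_j$ and $v_ja_0$ of the cores $J_e$ with $e\in F^0\setminus F^j$. These edges contain a new vertex, lie in no initial state of any $J_e$, and are different for different $j$.

\medskip\noindent{\bf Step 2. Writing $z_j$ as a sum of $4$-cycles.}
Let $z$ be balanced and supported on $G$, with $\|z\|\le1$. We claim that $z$ is a sum of alternately signed $4$-cycles of $G$ such that no edge is negative in two of them, and each edge which is negative in one of them is negative in $z$ or contains a vertex newly chosen for $z$.

We use induction on the number of edges of $z$. If $z\ne0$, let $x_1x_2\dots x_{2t}x_1$ be a shortest alternating closed trail, with $x_1x_2$ negative. If $t=2$, subtract it and apply induction. Otherwise $x_1,x_3,x_5$ are distinct by minimality. By~\eqref{eq:common} they have a new common neighbour $w$. Subtract from $z$ the two $4$-cycles
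\[
-x_1x_2+x_2x_3-x_3w+wx_1\qquad\text{and}\qquad-x_3x_4+x_4x_5-x_5w+wx_3.
\]
This deletes four edges of $z$, and creates the negative edge $wx_1$ and the positive edge $wx_5$. None of the four distinct edges $x_1x_2,x_3w,x_3x_4,x_5w$ is negative in the result. So the claim follows by induction.

Apply the claim to each $z_j$. Regard each resulting $4$-cycle as a core whose initial state consists of its two negative edges. Use Lemma~\ref{lem:box} to extend it by new vertices to a $c$-extendable $b$-box.

The initial states of all cores constructed for $F$ are pairwise edge-disjoint. Their union consists of $F^0$ and of edges which contain a new vertex. By~\eqref{eq:zj}, for each $j$ these cores have states whose total difference from the initial ones is $F^j-F^0$. Each shell edge contains a vertex which lies in no other box constructed for $F$. So the shells are edge-disjoint from each other and from these cores.

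\medskip\noindent{\bf Step 3. Replacing all cells simultaneously.}
For each cell, the construction uses at most $C$ new vertices and at most $C$ boxes, where $C$ depends only on $k$ and $b$. As all new vertices are distinct, the pattern of the construction (including the trails in Step 2) can be fixed before any vertex is chosen. If it has $f$ new vertices, then by~\eqref{eq:common} and Lemma~\ref{lem:box} these can be chosen in at least $(c/2)^Cn^f$ ways.

Apply Lemma~\ref{lem:greedy} with $\mu:=2C_0\xi^{1/9}$, with the vertex sets of the cells as root sets, and with $Z$ the union of $X$ and all cells of $\cS$. The edges which contain a new vertex of the construction for one cell then avoid $Z$ and the constructions for all other cells. Hence the family of all cores inherits (S1) and (S2) from $\cS$, and (B1) and (B2) hold. Finally, each vertex lies in at most $2C\sqrt\mu\,n\le\xi^{1/20}n$ boxes.
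\end{proof}

\subsection{Placing the graphs in the boxes}
It remains to pack $\cH$ in such a way that each core can be switched to any of its states.

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $s$ be the least prime larger than $\max\{m_0,\Delta\}$, and let $b:=\Delta s$. Choose constants with $\gamma\ll\rho\ll c\ll\sigma,1/k,1/\Delta$. Take the cores and boxes given by Lemma~\ref{lem:cores}. Each box has at most $C:=2m_0+kb$ vertices. Let $\mu:=\xi^{1/20}$, so there are at most $\mu n^2$ boxes.

\medskip\noindent{\bf Step 1. Assigning graphs to boxes.}
The \emph{type} of a vertex of $H\in\cH$ consists of its colour and the multiset of colours of its neighbours. Vertices of scattered sets have at most $k(\Delta+1)^k$ possible types. By~\eqref{eq:scattered}, there are one type and a subcollection $\cH'$ of at least $c\gamma n$ graphs, each of which has a scattered set of $\lfloor\rho n\rfloor$ vertices of this type. Call these vertices \emph{slots}, and let $r\in[\Delta]$ be their degree. After renaming the colours $1,\dots,k$, we may assume that every slot has colour $1$, and that its neighbours are ordered so that the $j$th has colour $\kappa(j)$. Here $\kappa\colon[r]\to\{2,\dots,k\}$ is the same for all slots, and $\kappa(1)=2$.

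Assign $s$ distinct graphs of $\cH'$ to each box, so that the boxes assigned to any one graph are vertex-disjoint and number at most $\rho n/(2m_0)$. This can be done greedily. Indeed, by (B3), at each step the two requirements exclude at most $sC\mu n+3sm_0\mu n/\rho<c\gamma n-s$ graphs.

\medskip\noindent{\bf Step 2. Embedding the neighbourhoods of slots.}
Consider a box $(B_1,\dots,B_k)$. Let its core have classes $\{v_1,\dots,v_m\}\subseteq B_1$ and $\{a_1,\dots,a_m\}\subseteq B_2$, and initial state $\{v_1a_1,\dots,v_ma_m\}$. For all $(j,t)\in([r]\times\Z_s)\setminus\{(1,0)\}$, choose distinct vertices $u(j,t)\in B_{\kappa(j)}$ outside the core. Let $U$ be the set of these vertices.

Let $H_t$, for $t\in\Z_s$, be the graphs assigned to the box. In each $H_t$ choose slots $x_{1,t},\dots,x_{m,t}$ which are used for no other box. Map
\[
x_{i,t}\mapsto v_i\qquad\text{and}\qquad(\text{$j$th neighbour of }x_{i,t})\mapsto
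\begin{cases}a_i&\text{if }(j,t+ij)=(1,0),\\ u(j,t+ij)&\text{otherwise.}\end{cases}
\]
Vertices of colour $\ell$ are mapped into $B_\ell$, so the edges inside each $N[x_{i,t}]$ are mapped to edges of the box. As $s$ is a prime larger than $m$ and $r$, the following hold.
\begin{enumerate}[label={\rm(P\arabic*)}]
\item For each $t$ the map is injective, since for fixed $j$ the values $t+ij$ with $i\in[m]$ are distinct.
\item For each $i$, the images of the sets $N_{H_t}(x_{i,t})$ with $t\in\Z_s$ partition $U\cup\{a_i\}$.
\item The images of the neighbourhoods of two different slots share at most one vertex, since for $j\ne j'$ the values $t+ij$ and $t+ij'$ determine $i$ and $t$.
\end{enumerate}
By (P2), the edges at the slots cover each edge between $\{v_1,\dots,v_m\}$ and $U$ exactly once, each edge $v_ia_i$ exactly once, and nothing else. By (P3), the edges inside the neighbourhoods have distinct images, and these avoid $B_1$. So no edge is used twice, and the edges used are the initial state of the core and some edges of the shell.

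Do this for every box. By (S1) and (B2), no edge is used twice overall, and the edges used in $X$ are exactly those of $Y_0$. By (P1) and Step 1, the partial map defined on each graph is injective.

\medskip\noindent{\bf Step 3. Completing the packing.}
Apply Lemma~\ref{lem:embed} with $p=1$ to the graphs of $\cH$ in turn. Here $I$ is the (possibly empty) set of slots used in Step 2, and $P_x:=N[x]$. Condition (A3) follows from (B1). Let $Z$ be the union of $X$, all boxes and the graphs embedded so far. Then $\Delta(Z)\le(\xi+C\mu+2\Delta\gamma)n\le\rho n$. We obtain a packing of $\cH$ into $G$ whose union $A^*$ satisfies $A^*\cap X=Y_0$. Let $A:=A^*\setminus Y_0$.

\medskip\noindent{\bf Step 4. Switching.}
Consider a box as in Step 2 and a permutation $\tau$ of $[m]$. For all $i$ and $t$, change the image of $x_{i,t}$ from $v_i$ to $v_{\tau(i)}$. The maps $V(H_t)\to V$ remain bijections. By (P2), each edge between $\{v_1,\dots,v_m\}$ and $U$ is still covered exactly once by the edges at these slots. So the sum of the images of all graphs in $\cH$ changes by exactly
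\[
\sum_{i\in[m]}v_{\tau(i)}a_i-\sum_{i\in[m]}v_ia_i .
\]
In this way the core can be switched to any of its states. Different boxes use distinct slots, and no two slots of a graph are adjacent. So all cores can be switched simultaneously, and the changes add up.

Now let $Y\subseteq X$ with $\partial Y=\partial Y_0$. By (S2), there are bijections $\phi_H\colon V(H)\to V$ with
\[
\sum_{H\in\cH}\phi_H(H)=A^*+Y-Y_0=A+Y.
\]
As $A$ and $Y$ are edge-disjoint, every pair has coefficient $0$ or $1$ on the right. Hence the graphs $\phi_H(H)$ form a decomposition of $A\cup Y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We now carry out the scheme from Section~2. For a collection $\cH'$ of regular graphs, let $r(\cH')$ be the sum of their degrees.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose constants with
\[
1/n_0\ll\eta\ll\nu\ll\rho\ll c\ll p\ll\gamma\ll\sigma,1/k,1/\Delta .
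\]
Let $d$ be the degree of $G$. By~\eqref{eq:bounds} we have $\hat\delta_k\ge k/(k+1)$, so $G$ is $\sigma$-dense. We may assume that $r(\cH)=d$. Indeed, if $n$ is even we can add perfect matchings to $\cH$. If $n$ is odd, then all degrees involved are even and we can add Hamilton cycles. All graphs in $\cH$ are $\eta$-admissible, and $|\cH|\ge n/(2\Delta)$.

Partition $\cH$ into $\cH_1,\cH_2,\cH_3$ with $|\cH_1|=\lceil\gamma n\rceil$ and $|\cH_2|=\lfloor\rho n/\Delta\rfloor$. Obtain $\cH_2'$ from $\cH_2$ by deleting $\lceil\nu n\rceil$ graphs. Let $\ell:=r(\cH_2)-r(\cH'_2)$, so $\nu n\le\ell\le2\Delta\nu n$.

\medskip\noindent{\bf Step 1. Choosing the reserve and the absorber.}
By~\eqref{eq:common} and Chernoff's bound, some outcome $X$ of $G_p$ has the property in Lemma~\ref{lem:embed}, satisfies $\Delta(X)\le2pn$, and is such that any set of at most $k+1$ vertices has at least $p^{k+1}\sigma n/2$ common neighbours in $X$. Choosing $w_1,\dots,w_k$ one at a time, we see that
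\begin{equation}\label{eq:two}
\text{every tuple $(B_1,\dots,B_k)$ with two vertices in total is $c$-extendable in $X$.}
\end{equation}

Pack $\cH'_2$ into $X$ by applying Lemma~\ref{lem:embed} repeatedly, with $I=\emptyset$ and with $Z$ the union of the graphs embedded so far. Let $Z_0$ be the union of this packing. We discard the packing itself and use only that $Z_0$ is $r(\cH'_2)$-regular. Let $A\subseteq G\setminus X$ be given by Lemma~\ref{lem:absorb}, applied to $\cH_1$ with $\xi:=2p$ and $Y_0:=X\setminus Z_0$.

\medskip\noindent{\bf Step 2. Packing $\cH_3$.}
Since $A\cup Y_0$ decomposes into $\cH_1$, it is $r(\cH_1)$-regular. So $G':=G\setminus(A\cup X)$ is regular of degree
\[
d-r(\cH_1)-r(\cH'_2)=r(\cH_3)+\ell .
\]
This degree is at least $(\hat\delta_k+\sigma/2)n$, and $e(\cH_3)=e(G')-\ell n/2\le(1-\nu)e(G')$. By Theorem~\ref{thm:approx}, $\cH_3$ packs into $G'$. The uncovered edges of $G'$ form an $\ell$-regular graph $L$.

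\medskip\noindent{\bf Step 3. Covering the leftover.}
By Vizing's theorem, $L$ splits into $\ell+1$ matchings, and hence into at most $(\ell+1)/\rho\le|\cH_2|$ matchings of size at most $\rho n$. Denote these by $M_H$ for $H\in\cH_2$, allowing some to be empty.

Consider the graphs $H\in\cH_2$ in turn. By~\eqref{eq:scattered}, $H$ has a scattered set $I$ of size $e(M_H)$. For $x\in I$, let $P_x$ consist of $x$ and one of its neighbours. Let $\phi_0$ map the sets $P_x$ onto the distinct edges of $M_H$. By~\eqref{eq:two}, Lemma~\ref{lem:embed} extends $\phi_0$ to an embedding of $H$ whose other edges lie in $X$ and avoid the graphs of $\cH_2$ embedded earlier. Altogether, we obtain a decomposition of $L\cup Z_1$ into $\cH_2$ for some $Z_1\subseteq X$.

\medskip\noindent{\bf Step 4. Absorbing the rest of the reserve.}
The graph $Z_1$ is regular of degree $r(\cH_2)-\ell=r(\cH'_2)$. Therefore $Y:=X\setminus Z_1$ satisfies $\partial Y=\partial Y_0$, and $A\cup Y$ decomposes into $\cH_1$. The graphs $G'\setminus L$, $L\cup Z_1$ and $A\cup Y$ partition $G$. They decompose into $\cH_3$, $\cH_2$ and $\cH_1$ respectively, which proves the theorem.
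\end{proof}

To deduce Theorem~\ref{thm:factors}, we combine a bounded number of $F$-factors at a time into a regular admissible graph.

\begin{proof}[Proof of Theorem~\ref{thm:factors}]
A decomposition consists of $t$ factors, and all degrees in each factor lie in $\delta(F)+g\Z$. So the conditions are necessary.

Conversely, the pairs $(t',d')\in\Z^2$ with $2e(F)t'=fd'$ and $d'-t'\delta(F)\in g\Z$ are the multiples of one pair $(t_0,d_0)$ of positive integers. For a bijection $\pi\colon V(F)\to[f]$, let $\mathbf d_\pi\in\Z^f$ have $j$th entry $d_F(\pi^{-1}(j))$. By considering transpositions, we see that the differences of these vectors generate all vectors in $(g\Z)^f$ with sum zero. Each $d_0\mathbf1-t_0\mathbf d_\pi$ is such a vector. Hence $d_0\mathbf1=\sum_\pi c_\pi\mathbf d_\pi$ for some integers $c_\pi$ with sum $t_0$. Also $f!\,d_0\mathbf1=t_0\sum_\pi\mathbf d_\pi$. So if $s=af!+b$ with $0\le b<f!$, then
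\[
sd_0\mathbf1=\sum_\pi(at_0+bc_\pi)\mathbf d_\pi .
\]
The coefficients add up to $st_0$, and they are non-negative once $s\ge s_0$ for a suitable $s_0=s_0(F)$. Thus for $s_0\le s\le2s_0$ there are bijections $\pi_1,\dots,\pi_{st_0}$ with $\sum_i\mathbf d_{\pi_i}=sd_0\mathbf1$.

Let $\psi\colon V(F)\to[k]$ be a proper colouring and let $N:=n/f$. For $i\in[st_0]$, define an $F$-factor on $[f]\times\Z_N$ by the embeddings
\[
u\mapsto\big(\pi_i(u),\,x+(ki+1)\psi(u)\big)\qquad\text{for }x\in\Z_N .
\]
For each edge of this factor, the second coordinates of its ends have cyclic distance $(ki+1)j$ for some $j\in[k-1]$. This number determines $j$ and $i$. So the factors are edge-disjoint, and their union $H_s$ is $sd_0$-regular. The distances are less than a constant $C=C(F,k)$, so $H_s$ is $\eta$-separable for any fixed $\eta>0$ and large $n$.

We next check that $H_s$ is $(k,\eta)$-chromatic. Represent the second coordinates by $x\in\{0,\dots,N-1\}$. No distance above is divisible by $k$. So if we ignore the edges which wrap around, the residue classes of $x$ modulo $k$ are independent sets. Those edges are properly coloured too if we use the colour $x\bmod k$ near $0$ and the colour $(x-N)\bmod k$ near $N-1$, with residues taken in $[k]$. These two colourings of the residue classes differ by fewer than $k$ transpositions. To exchange the colours $(i,j)$ of two classes, colour them $(0,j)$ on an interval of length $C$, then $(0,i)$ on the next such interval, and $(j,i)$ thereafter. Performing the exchanges far apart from each other gives a proper colouring in which only a bounded number of vertices have colour $0$.

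Finally, since $n$ is large, the integer $t/t_0=d/d_0$ is a sum of integers $s$ with $s_0\le s\le2s_0$. By Theorem~\ref{thm:main} with $\Delta:=2s_0d_0$, the graph $G$ decomposes into the corresponding graphs $H_s$, and hence into $F$-factors.
\end{proof}

\end{document}
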